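# Global uniqueness for electroseismic imaging from local data at one frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that measurements at one frequency, in an arbitrarily small open set, determine all eleven smooth coefficients of Pride's fully coupled Maxwell–Biot system throughout a connected three-dimensional medium. No weak-coupling approximation, smallness or geometric condition is used. If the medium is known, homogeneous and generic in the measurement set, current sources and displacement receivers suffice. We also prove uniqueness from an arbitrary boundary patch for the Pride, Maxwell and Lamé systems, given the Taylor series of the coefficients on that patch. The main tool is a Hartogs-type extension theorem, with polynomial growth at the diagonal, for arbitrary systems of Laplace type.

## 1. Introduction

### 1.1 The model

At frequency $\omega>0$, Pride's equations [Pr] are

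$$\operatorname{curl}E=i\omega\mu H_0,\qquad \operatorname{curl}H_0=(\sigma-i\omega\epsilon)E+LF+J_s,\qquad -i\omega w=LE+kF,$$

$$\operatorname{div}\tau=-\omega^2(\rho u+\rho_fw),\quad \tau=(\lambda\operatorname{div}u+C\operatorname{div}w)I+2Ge(u),\quad -p=C\operatorname{div}u+M\operatorname{div}w .$$

Here $F=\omega^2\rho_fu-\nabla p$, $e(u)$ is the symmetric gradient, and $k$ is permeability divided by viscosity. The eleven coefficients are $\epsilon,\sigma,\mu,L,k,\rho,\rho_f,\lambda,G,C,M$. Put

$$\nu=\omega^2\mu,\quad a=\epsilon+\frac{i\sigma}{\omega},\quad b=\frac{iL}{\omega},\quad c=\frac{ik}{\omega},\quad \rho_*=\omega^2\rho,\quad \varrho=\omega^2\rho_f,$$

$$\lambda_*=\lambda-C^2/M,\qquad \alpha=C/M,\qquad \beta=1/M .$$

For $\mathbf u=(E,u,p)$ define

$$H=\nu^{-1}\operatorname{curl}E,\quad \vartheta=\operatorname{div}u,\quad F=\varrho u-\nabla p,\quad D=aE+bF,\quad w=bE+cF,$$

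and $\tau=(\lambda_*\vartheta-\alpha p)I+2Ge(u)$. The equations become $\mathcal L\mathbf u=(iJ_s/\omega,0,0)$, where

$$\mathcal L\mathbf u=\big(\operatorname{curl}H-D,\ \ -\operatorname{div}\tau-\rho_*u-\varrho w,\ \ -\operatorname{div}w-\alpha\vartheta-\beta p\big).$$

This operator equals its transpose, since it comes from the symmetric bilinear form

$$\mathfrak a(\mathbf u,\mathbf u')=\int \nu H\cdot H'-D\cdot E'-w\cdot F'+\tau:e(u')-\rho_*u\cdot u'-(\alpha\vartheta+\beta p)p' .$$

A *medium* is a list of smooth complex functions $(\nu,a,b,c,\rho_*,\varrho,\lambda_*,G,\alpha,\beta)$ such that

$$\nu,\quad a,\quad \kappa:=c-b^2/a,\quad G,\quad \lambda_*+G,\quad \lambda_*+2G$$

vanish nowhere. We consider three classes of media.

- **(P) Physical.** The eleven coefficients are real, all but $L$ and $\lambda$ are required to be positive, $3\lambda_*+2G>0$, and $L^2<\sigma k$. The nonvanishing conditions then hold. In particular $\operatorname{Im}\kappa>0$, because $\kappa$ is a Schur complement of a matrix with positive definite imaginary part.
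- **(C) Complex and coupled.** The product $b\varrho$ vanishes nowhere.
- **(D) Decoupled.** Here $b=\varrho=\alpha=\beta=0$ and $c=1$, so $\mathcal L$ is the direct sum of a Maxwell, a Lamé and a Laplace operator.

A *Green operator* on an open set $\Omega$ is a continuous linear map $\mathcal G:C_c^\infty(\Omega)^7\to\mathcal D'(\Omega)^7$ with $\mathcal L\mathcal G\phi=\phi=\mathcal G\mathcal L\phi$. The solution operator of any well-posed boundary value or radiation problem is one.

### 1.2 Results

**Theorem 1.** *Let $\Omega\subset\mathbb R^3$ be open and connected, and let $U\subset\Omega$ be open and nonempty. Let two media on $\Omega$ belong to the same class (P), (C) or (D), and have Green operators $\mathcal G,\tilde{\mathcal G}$. If*

$$\mathcal G\phi=\tilde{\mathcal G}\phi\ \text{ in }U\qquad\text{for all }\phi\in C_c^\infty(U)^7,$$

*then the media coincide on $\Omega$.*

The boundary conditions need not be known, or be the same for the two media. Some restriction on the class is necessary. If $b=\varrho=\alpha=0$ and $c,\beta$ are arbitrary, the substitution $p\mapsto gp$, with $g$ nowhere zero and $g=1$ on $U$, changes $(c,\beta)$ without changing the data.

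The electroseismic experiment uses only current sources, and records only ground motion.

**Corollary 2.** *Let two physical media on $\Omega$, with Green operators, have the same constant coefficients in a ball $U\subset\Omega$. Assume that $L\ne0$ and $\rho_f(\lambda+2G)\ne\rho C$ in $U$. If every current $J_s\in C_c^\infty(U)^3$ produces the same displacement $u|_U$ in both media, then the media coincide on $\Omega$.*

For boundary measurements, let $\Omega$ be bounded, connected and smooth, and let $\Gamma\subset\partial\Omega$ be any nonempty open set. Consider one of the following systems, with coefficients that are smooth and satisfy the stated conditions on $\overline\Omega$.

| System | Conditions | Dirichlet trace | Neumann trace |
|---|---|---|---|
| Pride | (P) | $(n\times E,u,p)$ | $(n\times H,\tau n,w\cdot n)$ |
| Maxwell | $\epsilon,\mu,\omega>0$, $\sigma\ge0$ | $n\times E$ | $n\times H$ |
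| Lamé | $G>0$, $3\lambda+2G>0$, $\omega\ge0$ | $u$ | $\tau n$ |

The Lamé system is $\operatorname{div}(\lambda\vartheta I+2Ge(u))+\omega^2\rho u=0$, with coefficients $\lambda,G,\omega^2\rho$. Let $\mathcal C_\Gamma$ be the set of pairs of traces on $\Gamma$ of finite-energy solutions whose Dirichlet trace is supported in $\Gamma$.

**Theorem 3.** *For each of these systems, two sets of coefficients that have the same $\mathcal C_\Gamma$ and agree to infinite order on $\Gamma$ are equal in $\Omega$.*

For the Maxwell and Lamé systems, recovery of the boundary Taylor series is a known, separate step [JM, NU, DDDZ]. I do not prove its analogue for Pride's system. Theorem 1 needs no such information.

### 1.3 Previous results

*Electroseismic imaging.* Chen–Yang [CY] and Chen–de Hoop [CdH] neglect one direction of the coupling and assume that $LE$ is known throughout the medium. They recover $L$ and the electric parameters for specially chosen sources. Inverse source problems for Biot's equations are treated in [BY, GLY]. Bonnetier–Triki–Xue [BTX] prove time-domain Hölder stability for the electric parameters and $L$ from measurements near the boundary. I know of no earlier uniqueness theorem for all the coefficients, even with data on the whole boundary.

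*Maxwell's equations.* Full-data uniqueness is due to Ola–Päivärinta–Somersalo [OPS]. The fixed-frequency partial-data theorems for general smooth coefficients require an inaccessible boundary lying in a plane or sphere [COS], a Carleman-type geometry [COST], or coefficients known near the whole boundary [BMR].

*Elasticity.* Full-data uniqueness was proved in 2026, in the static case [O3, DD] and at fixed frequency [DDDZ]. Local data were known to suffice for piecewise constant coefficients [BFV].

*Arbitrary patches.* OpenAI proved zero-frequency uniqueness from one patch for smooth metrics [O1], and for metrics with a rank-two unitary connection [O2]. The method is applied to scalar potentials in [CJLT]. These results do not cover the systems above, which have non-scalar principal parts and may be dissipative.

*Method and credit.* From [O1] I take the strategy of continuing a mixed Green kernel across product-type surfaces and using its flux to transfer solutions between media. Degree-raising operators on spherical harmonics also appear there, and in tensor tomography [PSU]. The cutoff-and-solve scheme follows Ehrenpreis's proof of Hartogs' theorem. Adjoining $\operatorname{div}u$ as an unknown is classical [AITY], and finite-type systems are used for elasticity in [DDDZ].

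The new ingredients are Theorem 4, which needs no symmetry or positivity and no closeness of the two operators, and the rigidity argument of Sections 5–6. No theorem from the 2026 papers is used in the proofs.

## 2. An extension theorem

Sections 2–4 do not involve Pride's system and reuse its letters. We write $B_r$ for the open ball of radius $r$ about the origin.

An operator is of *Laplace type* if it has the form $\Delta+\sum A_j\partial_j+A_0$, with smooth complex square matrices. Its solutions satisfy interior elliptic estimates and unique continuation from open sets.

Let $P_1,P_2$ be two such operators in three variables. They act on functions $K(x,y)\in\mathbb C^{n_1}\otimes\mathbb C^{n_2}$, with $P_1$ acting in $x$ on the first factor and $P_2$ in $y$ on the second. They commute, and $P_1+P_2$ is of Laplace type in $\mathbb R^6$. Put

$$dK=(P_1K,P_2K),\qquad d(f_1,f_2)=P_1f_2-P_2f_1,$$

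so that $d^2=0$. A Möbius change of variables, applied to both $x$ and $y$, turns each $P_j$ into a positive multiple of a Laplace-type operator. We absorb these factors into the $f_j$.

A function is *temperate* on an open set $A\subset\mathbb R^6$ if it is smooth on $A\setminus\{x=y\}$ and each derivative is $O(|x-y|^{-N})$ on each compact subset of $A$, for some $N$. Equations for such functions are understood off the diagonal.

**Theorem 4.** *Let $P_1,P_2$ be of Laplace type on a neighbourhood $\Omega$ of a point $x^0$ on the boundary of an open ball $B$. Put $U=B\cap\Omega$. Let $K$ be temperate on $(U\times\Omega)\cup(\Omega\times U)$, with $dK=0$. Then there are a ball $O\ni x^0$ and a temperate $\hat K$ on $O\times O$, with $d\hat K=0$, that equals $K$ wherever both are defined.*

We deduce this from the following proposition, proved in Sections 3–4.

**Proposition 5.** *There is an absolute constant $\delta_0>0$ with the following property. Let $P_1,P_2$ be of Laplace type on $\mathbb R^3$. Let $f$ be temperate on $\mathbb R^6$ and supported in $B_2\times B_2$, with $df=0$ outside $B(-e_3,\delta_0/2)^2$. Then $dV=f$ has a temperate solution on $\{x_3>1/2\}\times\mathbb R^3$ that vanishes for $|y|\ge4$.*

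### 2.1 Solving above a level set

A bounded continuous real function $\varphi$ is a *Carleman weight* for $P$ on $\mathcal O$, with threshold $\tau_0>0$, if

$$\|e^{\tau\varphi}v\|_{L^2}\le\|e^{\tau\varphi}Pv\|_{L^2}\qquad(v\in C_c^\infty(\mathcal O),\ \tau\ge\tau_0).$$

If $\mathcal O$ is bounded and $\psi$ is smooth without critical points on $\overline{\mathcal O}$, then $e^{\gamma\psi}$ is such a weight for large $\gamma$ [Hö, Ch. VIII].

**Lemma 6.** *Let $\varphi_j$ be Carleman weights for $P_j$ on $\mathcal O_j$, with threshold $\tau_0$ and $|\varphi_j|\le b$, where $b\ge1$. Put $\Phi=\varphi_1(x)+\varphi_2(y)$. Suppose $f\in C_c^\infty(\mathcal O_1\times\mathcal O_2)$ and $\operatorname{supp}df\subset\{\Phi\le0\}$. Then $dV=f$ has a smooth solution on $\{\Phi>0\}$, supported in the product of the two projections of $\operatorname{supp}f$, with*

$$\|V\|_{L^2(\Phi>\varepsilon)}\le\|e^{\tau_0\Phi}f\|_{L^2}+Cb\varepsilon^{-1}\|df\|_{L^2}\qquad(0<\varepsilon\le1).$$

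*Proof.* Invert $P_j$ on $P_jC_c^\infty$. Extend by continuity, and by zero on the orthogonal complement in $L^2(e^{2\tau\varphi_j})$. This gives a left inverse $R_j^\tau$ that is a contraction on that space. Operators acting in different variables commute, so

$$R_2^tf_2-R_1^sf_1=R_1^sR_2^t\,df .$$

If $|s-t|\le1/b$, the right side has norm at most $e^{2-\varepsilon t}\|df\|$ on $\{\Phi>\varepsilon\}$. Hence, along $\tau=\tau_0+n/b$, the sequences $R_1^\tau f_1$ and $R_2^\tau f_2$ converge there to a common limit $V$. Summing a geometric series gives the bound.

On $\{\Phi>0\}$ we have $P_2R_1^\tau f_1=f_2-R_1^\tau df\to f_2$. Thus $P_2V=f_2$, and likewise $P_1V=f_1$. Ellipticity gives smoothness. Finally, $R_1^\tau$ does not enlarge the support in $y$, and $R_2^\tau$ does not enlarge it in $x$. ∎

### 2.2 Proposition 5 implies Theorem 4

After a Möbius map and shrinking $\Omega$, we may assume that $x^0=e_3$, that $\Omega$ is a small ball about $e_3$, and that $U=\Omega\setminus F$ with $F=\overline{B_1}$. Choose $a>0$ with $F\cap\{x_3\ge1-3a\}\subset\Omega$.

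**Step 1: an extension away from the diagonal.** On the disjoint sets

$$\mathcal O_1=\Omega\cap\{x_3>1-a\},\qquad \mathcal O_2=\Omega\cap\{|y_3-1+2a|<a\}$$

use the Carleman weights

$$\varphi_1=A(e^{\gamma(x_3-1)}-1),\qquad \varphi_2=e^{\gamma\psi}-1,\qquad \psi=2+y_1-4a^{-2}(y_3-1+2a)^2 .$$

We have $\varphi_1\le0$ on $F$, and $\psi\le-1$ on the flat faces of $\mathcal O_2$. Take $A$ large, and then take a closed ball $F'$ concentric with $F$ and slightly larger. The set $\{\Phi\ge0\}\cap(F'\times F')$ is then compact in $\mathcal O_1\times\mathcal O_2$.

Let $\zeta\in C_c^\infty(\mathcal O_1\times\mathcal O_2)$ equal 1 near this set. Let $\chi$ vanish near $F\times F$ and equal 1 outside $F'\times F'$. Apply Lemma 6 to $\zeta\,d(\chi K)$. The function $\chi K-V$ is annihilated by $d$ on $\{\Phi>0\}$ and equals $K$ outside $F'\times F'$.

For small $\varepsilon\in(0,a)$, the set $\{\Phi>0\}$ contains $A_1\times A_2$, where

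$$A_1=\Omega\cap\{x_3>1-\varepsilon\},\qquad A_2=\Omega\cap\{|y_3-1+2a|<\varepsilon\}.$$

Both sets are convex, and neither lies in $F'$. By unique continuation in one variable at a time, $\chi K-V=K$ on $(A_1\times A_2)\setminus(F\times F)$. The same argument applies on $A_2\times A_1$. So $K$ extends to $(\Omega\times\Omega)\setminus Z$, where

$$Z=(F\times F)\setminus\big((A_1\times A_2)\cup(A_2\times A_1)\big).$$

**Step 2: shrinking the error set.** Now let $\zeta(t)$ vanish for $t\le1-2a$ and equal 1 for $t\ge1-2a+\varepsilon/2$. Let $\chi$ vanish near $Z$ and equal 1 outside a small neighbourhood $Z'$ of $Z$. Extended by zero,

$$f=\zeta(x_3)\zeta(y_3)\,d(\chi K)$$

is temperate on $\mathbb R^6$. If a point of $Z$ has one variable in the transition layer of $\zeta$, its other variable has height at most $1-\varepsilon$. So for small $Z'$, the support of $df$ lies in $S\times S$, where $S=\overline{B_2}\cap\{x_3\le1-\varepsilon/2\}$.

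The Möbius maps that preserve $F$ and fix $\pm e_3$ include a group conjugate to the dilations. Since $e_3\notin S$, one of them maps $S$ into $B(-e_3,\delta_0/2)$. Use it as a new coordinate.

Fix a small ball $O$ about $e_3$ on which $\zeta=1$. Then take $Z'$ so small that $Z'\subset F''\times F''$, where $F''\subset B_2$ is a closed ball not containing $O$. Extend the $P_j$ to $\mathbb R^3$ by cutting off their lower-order coefficients away from $O$ and from the projections of $\operatorname{supp}f$.

Let $V$ be given by Proposition 5 and put $\hat K=\chi K-V$ on $O\times O$. For $x\in O\setminus F''$, unique continuation in $y$ gives $V(x,\cdot)=0$, so $\hat K=K$. Unique continuation in $x$, and then in $y$, extends this equality to all points where $K$ was originally defined. ∎

## 3. Reaching the diagonal

Let $f$ be as in Proposition 5, and put $z=x-y$. An *exterior solution* is a smooth solution of $dV=f$ on a set $\{x\in A,\ |z|>r(x)\}$ that vanishes for $|y|\ge4$. By unique continuation in $y$, any two exterior solutions agree on their common domain, and they vanish for $|x|>2$.

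For a real quadratic $\varphi$ with Hessian $\mathsf H$, write $e^{\tau\varphi}\Delta e^{-\tau\varphi}=\mathsf S+\mathsf A$, where $\mathsf S=\Delta+\tau^2|\nabla\varphi|^2$ and $\mathsf A=-2\tau\nabla\varphi\cdot\nabla-\tau\Delta\varphi$. Integration by parts gives

$$\|(\mathsf S+\mathsf A)v\|^2=\|\mathsf Sv\|^2+\|\mathsf Av\|^2+4\tau\!\int\mathsf H\nabla v\cdot\nabla\bar v+4\tau^3\!\int(\mathsf H\nabla\varphi\cdot\nabla\varphi)|v|^2. \tag{1}$$

### 3.1 The first solution

For a unit vector $\theta$, take on $B_3$

$$\varphi_1=\theta\cdot x+\tfrac{\delta_0}{18}|x|^2-2\delta_0,\qquad \varphi_2=-\theta\cdot y+\tfrac{\delta_0}{18}|y|^2 .$$

These are Carleman weights by (1). Apply Lemma 6 to $\chi(\theta\cdot z)f$, where $\chi$ vanishes below $\delta_0/2$ and equals 1 above $\delta_0$. After extension by zero, this gives a solution on $\{\theta\cdot z>2\delta_0\}$ supported in $B_2\times B_2$.

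Nonempty intersections of two such half-spaces are convex and unbounded, so the solutions agree on overlaps. We obtain an exterior solution on $\{|z|>2\delta_0\}$.

### 3.2 One local step

**Lemma 7.** *Let $\sigma$ exceed an absolute constant and put $h=\sigma^{-4}$. Suppose*

$$|x^0|\le2,\quad x^0_3\ge-\tfrac14,\quad \sigma\le s\le2\sigma,\quad e^{-4\sigma}\le r_0\le h^3 ,$$

*and let $r(x)=r_0\exp\big(-s(x_3-x_3^0)-(x_3-x_3^0)^2\big)$. Let $V$ be an exterior solution on $\{|x-x^0|<2h,\ |z|>r(x)\}$ with $|V|\le M$, where $M\ge1$. Then there is an exterior solution on*

$$\{|x-x^0|<h^4,\ |z|>(1-h^3)r(x)\}$$

*bounded by $Me^{C\sigma}$, where $C$ depends only on $f,P_1,P_2$.*

*Proof.* Translate $x^0$ to 0. All $o(\cdot)$ terms refer to $\sigma\to\infty$ and are independent of $f,P_1,P_2$.

**Coordinates.** Use the Möbius coordinate

$$\tilde x=\frac{x-\frac s2|x|^2e_3}{J(x)},\qquad J(x)=1-sx_3+\tfrac{s^2}4|x|^2 .$$

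Then $\tilde z=\tilde x-\tilde y$ satisfies $|\tilde z|=|z|/\sqrt{J(x)J(y)}$. Put

$$\psi(x)=\tfrac{s^2}4(x_1^2+x_2^2-x_3^2)+x_3^2 .$$

Taylor's formula gives $r(x)/J(x)=r_0(1-\psi(x)+O(\sigma^3h^3))$ for $|x|\le2h$. Both $\sigma^3h^3$ and $\sigma r_0$ are $o(h^2)$. Hence, on the set $Z=\{\tilde x,\tilde y\in B_h,\ |z|\le(1+h^3)r(x)\}$,

$$|\tilde z|/r_0\le1-\tfrac12\psi(\tilde x)-\tfrac12\psi(\tilde y)+o(h^2). \tag{2}$$

**Weights.** Write $\psi(x)-|x|^2/4=\mathsf Hx\cdot x$. For a unit vector $\theta$, define on $B_h$

$$\varphi_1=\frac{\theta\cdot\tilde x}{r_0}+\tfrac12\mathsf H\tilde x\cdot\tilde x-1+\frac{h^2}{100},\qquad \varphi_2=-\frac{\theta\cdot\tilde y}{r_0}+\tfrac12\mathsf H\tilde y\cdot\tilde y .$$

The two smallest eigenvalues of $\mathsf H$ have sum $1/2$. Therefore, for real $\xi$,

$$\mathsf H\xi\cdot\xi+(\mathsf H\theta\cdot\theta)|\xi|^2\ge\tfrac12|\xi|^2-C\sigma^2|\xi||\theta\cdot\xi| .$$

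Let $\tau\ge1$, and put

$$\ell=\tau/r_0,\qquad \mathcal N^2=\|\nabla v\|^2+\ell^2\|v\|^2,\qquad \mathcal E=\ell^{-1}(\|\mathsf Sv\|+\|\mathsf Av\|)+r_0\sigma^2\mathcal N .$$

Since $\tau\nabla\varphi_j=\ell(\pm\theta+O(r_0\sigma^2))$, the definitions of $\mathsf A$ and $\mathsf S$ give

$$\|\theta\cdot\nabla v\|\le C\mathcal E,\qquad \big|\|\nabla v\|^2-\ell^2\|v\|^2\big|\le C\mathcal E\mathcal N .$$

So the last two terms of (1) have sum at least $\tau(\mathcal N^2-C\sigma^2\mathcal E\mathcal N)$, with an absolute constant $C$. As $r_0\sigma^4\le\sigma^{-8}$, it follows that $\|(\mathsf S+\mathsf A)v\|^2\ge\tau\mathcal N^2/2$.

The lower-order coefficients of $P_j$ are $O(\sigma)$ in the new coordinate. Thus the $\varphi_j$ are Carleman weights with threshold $\tau_0=C\sigma^2$. Also $|\varphi_j|\le1/r_0$. By (2),

$$\Phi\le\frac{h^2}{100}-\frac{|\tilde x|^2+|\tilde y|^2}8+o(h^2)\quad\text{on }Z. \tag{3}$$

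**Solving.** Let $\chi$ pass from 0 to 1 as $|z|/r(x)$ passes from $1+h^3/2$ to $1+h^3$. Let $\zeta$ be a cutoff supported in $\{|\tilde x|,|\tilde y|<h/2,\ |\tilde z|>r_0/4\}$ and equal to 1 on $\{|\tilde x|,|\tilde y|\le h/3,\ |\tilde z|\ge r_0/2\}$. Then

$$f'=\zeta\,(f-d(\chi V))$$

is smooth and supported in $Z$. By (3), and because $\Phi<0$ where $|\tilde z|\le r_0/2$, we have $\operatorname{supp}df'\subset\{\Phi\le0\}$.

Interior estimates and the temperateness of $f$ cost only fixed powers of $1/r_0\le e^{4\sigma}$. Hence $\|f'\|+\|df'\|\le Me^{C\sigma}$. By (3), $\tau_0\Phi\le C$ on $\operatorname{supp}f'$.

Lemma 6 now gives solutions $V_\theta$ of $dV_\theta=f'$ that vanish for $|\tilde y|>h/2$. Restrict $V_\theta$ to the convex set

$$C_\theta=\Big\{|\tilde x|<h^2,\ |\tilde y|<h,\ \theta\cdot\tilde z>\max\big((1-\tfrac{h^2}{400})r_0,\ \tfrac12|\tilde z|\big)\Big\}.$$

There the quadratic terms of $\Phi$ are $O(\sigma^2(h^4+|\tilde z|^2))=o(h^2)\,\theta\cdot\tilde z/r_0$. So $\Phi>h^2/200$ on $C_\theta$, and $\|V_\theta\|_{L^2(C_\theta)}\le Me^{C\sigma}$.

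**Patching.** A nonempty intersection $C_\theta\cap C_{\theta'}$ contains points with $|\tilde y|>h/2$, as one sees by moving $\tilde y$ radially away from $\tilde x$. So the $V_\theta$ patch to a function $V'$, which we extend by zero in $y$.

On $\{|\tilde x|<h^2,\ |\tilde z|>(1-h^2/400)r_0\}$ we have $d(\chi V+V')=f$. This set contains the set in the statement, with a margin of order $h^2r_0$. Interior estimates give the pointwise bound. ∎

### 3.3 Iteration

Fix a large absolute integer $k_0$ and set $\delta_0=2^{-k_0}/3$. Put $t_{k_0}=-1/4$ and $t_{k+1}=t_k+3k^{-2}$, so that $t_k<-1/8$ for all $k$.

We claim that there is an exterior solution on $\{x_3>t_k,\ |z|>2^{-k}\}$ bounded by $\exp(Ck^{29})$. Section 3.1 gives this for $k=k_0$. Assume it for $k$, and set

$$\sigma=k^2,\quad h=\sigma^{-4},\quad \delta=2^{-k},\quad r_R(x)=R\exp\big(-\sigma(x_3-t_k)-(x_3-t_k)^2\big).$$

Consider the domains

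$$\mathcal D_R=\{x_3>t_k,\ |z|>\min(\delta,r_R(x))\}.$$

Only $|x|\le2$ matters, since we take $V=0$ elsewhere. For $R=e^{4\sigma}$ we therefore already have a solution on $\mathcal D_R$.

Suppose we have one on $\mathcal D_R$, with $R\ge6\delta$. Near a point $x^0$ with $r_R(x^0)>2\delta$, replacing $R$ by $(1-h^3)R$ changes nothing. If $r_R(x^0)\le2\delta$, then

$$x_3^0-t_k\ge\frac1{2\sigma}>2h,\qquad e^{-4\sigma}\le r_R(x^0)\le h^3 .$$

So Lemma 7 applies, with $s=\sigma+2(x^0_3-t_k)$. The local solutions patch to a solution on $\mathcal D_{(1-h^3)R}$, and the bound is multiplied by $e^{C\sigma}$.

After $O(\sigma^{13})$ such steps we have $R<6\delta$. Then $r_R<6e^{-3}\delta<\delta/2$ for $x_3>t_{k+1}$. The logarithm of the bound has increased by $O(\sigma^{14})=O(k^{28})$, which proves the claim.

We now have an exterior solution on $\{x_3>-1/8,\ z\ne0\}$. By interior estimates,

$$|\partial^\gamma V|\le C_\gamma\exp\big(C\log^{29}(1/|z|)\big)\qquad(x_3>-\tfrac1{16},\ |z|<\tfrac12). \tag{4}$$

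## 4. Polynomial growth

It remains to improve (4) to a power of $|z|$. Put $X=(x+y)/2$ and $z=r\theta$ with $|\theta|=1$. Then

$$\Delta_x-\Delta_y=2\mathsf E,\quad \mathsf E:=\nabla_X\cdot\nabla_z,\qquad \Delta_x+\Delta_y=2\Delta_z+\tfrac12\Delta_X .$$

Fix $N\ge2$ such that the derivatives of $f$ of order at most two are $O(r^{1-N})$. For a large parameter $\sigma$, define

$$R=re^{\sigma X_3},\qquad w=R^N\exp(-R^{-1/5}),\qquad \|v\|^2=\int w^2|v|^2\,dX\,d\theta\,\frac{dr}r .$$

All functions in this section have bounded support and satisfy bounds of the form (4). Their weighted norms are therefore finite, and integration by parts produces no terms at $r=0$. Constants are independent of $\sigma$.

**Lemma 8.** *For $\sigma\ge1$,*

$$\sigma\big(\|v\|+\|r\nabla_zv\|\big)\lesssim\|r\mathsf Ev\|+\sigma\|r^2\Delta_zv\|+\|r^2\Delta_z\nabla_Xv\| .$$

*Proof.* Multiplication by $\theta_j$ splits as $\theta_j^++\theta_j^-$. These bounded operators raise and lower the degree of a spherical harmonic by one.

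Let $Y$ be a homogeneous harmonic polynomial of degree $l$, and let $k\in\mathbb C^3$. Then $(k\cdot\theta^+)Y$ is the restriction to the sphere of the harmonic polynomial

$$Y^+=(k\cdot z)Y-\frac{|z|^2}{2l+1}\,k\cdot\nabla Y .$$

Use the Fischer norm $|\cdot|_F$, for which $\partial_j$ is the adjoint of $z_j$. Since $\sum_j|\partial_jY|_F^2=l|Y|_F^2$,

$$|Y^+|_F^2=|k|^2|Y|_F^2+|\bar k\cdot\nabla Y|_F^2-\frac2{2l+1}|k\cdot\nabla Y|_F^2\ge\frac{|k|^2|Y|_F^2}{2l+1}.$$

On harmonics of degree $l$, $|Y|_F^2$ is $(2l+1)!!$ times the mean of $|Y|^2$ over the sphere. Hence

$$\|(k\cdot\theta^+)Y\|_{L^2(S^2)}\ge\frac{|k|}{2(l+1)}\|Y\|_{L^2(S^2)}. \tag{5}$$

Let $\Lambda$ act as $l$ on harmonics of degree $l$. Put $v^+=(r\partial_r-\Lambda)v$ and $v^-=(r\partial_r+\Lambda+1)v$. Then

$$r\nabla_zv=\theta^+v^++\theta^-v^-,\qquad (2\Lambda+1)v=v^--v^+,$$

$$r^2\Delta_zv=(r\partial_r+\Lambda+1)v^+=(r\partial_r-\Lambda)v^- .$$

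It suffices to estimate $v^\pm$. Pair the last expression with $v^-$ and use $r\partial_rw\ge w$. This gives $\|v^-\|\le\|r^2\Delta_zv\|$, and likewise $\|\nabla_Xv^-\|\le\|r^2\Delta_z\nabla_Xv\|$.

Let $\nabla'$ be the $X$-gradient at fixed $R$ and $\theta$, so that $\nabla_X=\nabla'+\sigma e_3r\partial_r$. The identities above give

$$\sum_l\theta^+\cdot\big(\nabla'-\sigma(l+1)e_3\big)v_l^+=r\mathsf Ev-\theta^-\cdot\nabla_Xv^--\sigma\theta_3^+r^2\Delta_zv ,$$

where $v^+_l$ is the component of degree $l$. The summands are orthogonal. The measure is $dX\,d\theta\,dR/R$, and the weight depends only on $R$. So we may take the Fourier transform in $X$ at fixed $R$ and apply (5) with $k=i\xi-\sigma(l+1)e_3$. Since $|k|\ge\sigma(l+1)$, the left side has norm at least $\frac\sigma2\|v^+\|$. ∎

**End of the proof of Proposition 5.** Let

$$v=\chi_1(\sigma X_3)\chi_2(\sigma^5r)V .$$

Here $\chi_1$ passes from 0 to 1 on $[0,1]$, and $\chi_2$ passes from 1 to 0 on $[1/2,1]$. We first claim that

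$$\mathcal E:=\sum_{j\le2}\|\nabla_X^j\,dv\|\le e^{C\sigma}. \tag{6}$$

On $\operatorname{supp}v$ we have $w\le r^Ne^{3N\sigma}$, which handles the terms containing $f$. Where $\chi_1$ is differentiated, $r\le R\le er$, and the decay of $w$ dominates (4). Where $\chi_2$ is differentiated, (4) costs only $\exp(C\log^{29}\sigma)$. This proves (6).

Write $\nabla$ for the full gradient in $\mathbb R^6$. Differentiating the two equations for $v$ gives, for $j\le2$,

$$|\mathsf E\nabla_X^jv|+|(\Delta_z+\tfrac14\Delta_X)\nabla_X^jv|\lesssim\sum_{i\le j}\big(|\nabla\nabla_X^iv|+|\nabla_X^iv|\big)+|\nabla_X^jdv|. \tag{7}$$

On $\operatorname{supp}v$ we have $R\ge r$ and $\sigma\le r^{-1/5}$. Hence $|\nabla_X\log w|\lesssim r^{-2/5}$ and $|\nabla\log w|\lesssim r^{-6/5}$ there. For $g$ with the same support and $0\le t\le2$, it follows that

$$\|r^{t+6/5}\nabla g\|\lesssim\|r^tg\|+\|r^{t+12/5}(\Delta_z+\tfrac14\Delta_X)g\|, \tag{8}$$

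$$\|r^{t+3/5}\nabla_Xg\|\lesssim\|r^{t+8/5}\mathsf Eg\|+\|r^{t+6/5}\nabla_zg\|. \tag{9}$$

Inequality (8) is the usual energy estimate, obtained by one integration by parts. For (9), let $W=w^2r^{2t+6/5-3}$, $\mathbf a=Wz$ and $g_i=\partial_{X_i}g$. With summation over repeated indices and the measure $dX\,dz$, integration by parts gives

$$\int(\partial_{z_i}\mathbf a_j)g_i\bar g_j=-2\operatorname{Re}\int\mathbf a_j\bar g_j\,\mathsf Eg+\int\big[(\partial_{X_j}\mathbf a_j)g_i-(\partial_{X_i}\mathbf a_j)g_j\big]\partial_{z_i}\bar g .$$

Since $W$ increases in $r$, the left side is at least $\int W|\nabla_Xg|^2$. Also $|\nabla_X\mathbf a|\lesssim r^{3/5}W$. The Cauchy–Schwarz inequality gives (9).

Put

$$a_j=\|r^{3j/5}\nabla_X^jv\|,\qquad b_j=\|r^{(3j+6)/5}\nabla\nabla_X^jv\| .$$

For $j\le2$, (7)–(9) give

$$b_j\lesssim a_j+\sigma^{-6}\sum_{i\le j}(a_i+b_i)+\mathcal E,\qquad a_{j+1}\lesssim\sum_{i\le j}(a_i+b_i)+\mathcal E .$$

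For large $\sigma$, induction shows that $a_0,\dots,a_3$ and $b_0,b_1,b_2$ are all $\lesssim\|v\|+\mathcal E$.

Let $I=\|v\|+\|r\nabla_zv\|$. By (7) and $\sigma r^2\le r^{9/5}$,

$$\|r\mathsf Ev\|\lesssim I+a_1+\mathcal E,\qquad \sigma\|r^2\Delta_zv\|+\|r^2\Delta_z\nabla_Xv\|\lesssim\sum_{j\le3}a_j+b_0+b_1+\mathcal E .$$

Lemma 8 now gives $\sigma I\lesssim I+\mathcal E$. Thus $I\le e^{C\sigma}$ for all large $\sigma$.

On the set $\{X_3\ge1/4,\ e^{-\sigma/4}\le r\le\sigma^{-5}/2\}$ we have $v=V$ and $w\ge1/e$. Given a small $\delta$, choose $\sigma=4\log(1/\delta)$. The $L^2$ norm of $V$ on $\{X_3\ge1/4,\ \delta\le r\le4\delta\}$ is then at most $\delta^{-C}$. By interior estimates, $V$ is temperate for $x_3>1/2$. This proves Proposition 5 and Theorem 4. ∎

## 5. Jets of solutions of Pride's system

We return to the notation of Section 1. Call $E,H,p,u,\vartheta$ the *fields* of a solution of $\mathcal L\mathbf u=0$. We use two systems of weights, indexed by $\iota\in\{0,1\}$:

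$$\operatorname{wt}u=\operatorname{wt}\vartheta=0,\qquad \operatorname{wt}p=\iota-1,\qquad \operatorname{wt}E=\operatorname{wt}H=\iota .$$

Each derivative adds one to the weight. An *expression of weight at most $n$* is a linear combination, with smooth coefficients, of derivatives of fields of weight at most $n$. Thus $F,D,w$ have weight at most $\iota$.

For both values of $\iota$, each of

$$\operatorname{curl}E,\ \ \operatorname{div}E,\ \ \operatorname{curl}H,\ \ \operatorname{div}H,\ \ \Delta p,\ \ \operatorname{div}u,\ \ \Delta u,\ \ \Delta\vartheta \tag{10}$$

equals, on solutions, an expression of strictly smaller weight. This is clear for the curls and for $\operatorname{div}u=\vartheta$. For $\operatorname{div}H$ it follows from $\operatorname{div}(\nu H)=0$.

Since $ac-b^2\ne0$, the equations $\operatorname{div}D=0$ and $\operatorname{div}w=-\alpha\vartheta-\beta p$ express $\operatorname{div}E$ and $\operatorname{div}F$ through $E,F,\vartheta,p$. This also handles $\Delta p=\operatorname{div}(\varrho u)-\operatorname{div}F$.

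The momentum equation

$$G\Delta u+(\lambda_*+G)\nabla\vartheta+2e(u)\nabla G+\vartheta\nabla\lambda_*-\nabla(\alpha p)+\rho_*u+\varrho w=0 \tag{11}$$

handles $\Delta u$. Its divergence expresses $(\lambda_*+2G)\Delta\vartheta$ through $\Delta u,\Delta p,\operatorname{div}w,w$, and derivatives of $u,\vartheta,p$ of order at most one. This handles $\Delta\vartheta$.

Consequently, for every field $Y$,

$$\Delta Y\ \text{ equals an expression of weight at most }\operatorname{wt}Y+1. \tag{12}$$

Taking $\iota=0$, we see that

$$Q\mathbf u=(E,H,u,\vartheta,p,\nabla p)$$

solves a system of Laplace type. This also holds for distributional solutions, which are therefore smooth and have the unique continuation property.

Let $\mathcal R=\mathbb C[\xi_1,\xi_2,\xi_3]/(\xi\cdot\xi)$. Take constant-coefficient expressions in each field modulo the expressions (10) and their derivatives. This gives the following graded modules:

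- $\mathcal R$, for $p$ and for $\vartheta$;
- $\mathcal R^3/\mathcal R\xi$, for $u$;
- the ideal $(\xi_1,\xi_2,\xi_3)\subset\mathcal R$, for $E$ and for $H$, through $\partial^\gamma E_i\mapsto\xi^\gamma\xi_i$.

**Multiplication by a nonzero linear form $k\cdot\xi$ is injective on each module.** For the first and third, this holds because $\mathcal R$ is a domain. For the second, suppose $(k\cdot\xi)v=h\xi$. The ring $\mathcal R/(k\cdot\xi)$ has the form $\mathbb C[s,t]/(q)$ with $q\neq0$, and there $sh=th=0$. This forces $q\mid h$. Thus $h=(k\cdot\xi)h'$ in $\mathcal R$, and $v=h'\xi$.

In each degree of each module, choose partial derivatives whose classes form a basis. Call these derivatives *free*. By (10) and induction, a derivative of weight $n$ equals, on solutions, the combination of free derivatives representing its class, plus a smooth combination of free derivatives of weight less than $n$.

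**Lemma 9.** *At any point, any finite set of free derivatives takes arbitrary prescribed values on some local solution.*

*Proof.* Rescale $x=x^0+\varepsilon x'$ and multiply $E,H$ by $\varepsilon$. This multiplies each free derivative by a nonzero constant. The curl equations become $\operatorname{curl}E=\varepsilon\nu H$ and $\operatorname{curl}H=\varepsilon D$. The coefficients $(\varrho,\alpha,\beta,\rho_*)$ become $(\varepsilon\varrho,\varepsilon\alpha,\varepsilon^2\beta,\varepsilon^2\rho_*)$.

On the closed unit ball let $\mathcal Iv(x)=\int_0^1t\,v(tx)\times x\,dt$. This operator is bounded on Hölder spaces, and $\operatorname{curl}\mathcal Iv=v$ if $\operatorname{div}v=0$. Fix a large $n$. Given $(\phi,\psi,p,u)\in C^{n+2,1/2}$, define $E,H$ by solving

$$E=\nabla\phi+\varepsilon\mathcal I(\nu H),\qquad H=\nabla\psi+\varepsilon\mathcal ID$$

with a Neumann series. It remains to impose $\operatorname{div}(\nu H)=\operatorname{div}D=0$ and the two mechanical equations. As an operator $C^{n+2,1/2}\to C^{n,1/2}$, these form an $O(\varepsilon)$ perturbation of the constant-coefficient operator

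$$\big(\nu\Delta\psi,\ \ a\Delta\phi-b\Delta p,\ \ b\Delta\phi-c\Delta p,\ \ G\Delta u+(\lambda_*+G)\nabla\operatorname{div}u\big).$$

This operator is elliptic. It has a bounded right inverse, given by extension and convolution with a fundamental solution. So each of its polynomial solutions is a $C^{n+2}$ limit of solutions of the rescaled systems. Surjectivity onto a finite-dimensional space is an open condition, so it suffices to treat these polynomial solutions.

The functions $\phi,\psi,p$ are arbitrary harmonic polynomials, which settles $E,H,p$. The homogeneous Lamé solutions of degree $j$ form a space of dimension at least $3(2j+1)$. The free derivatives of $u$ of order $j$ and of $\vartheta$ of order $j-1$ number

$$\dim(\mathcal R^3/\mathcal R\xi)_j+\dim\mathcal R_{j-1}=3(2j+1).$$

If they all vanish, then the harmonic polynomial $\vartheta$ is zero. Then $u$ is harmonic and divergence-free, so $u=0$ too. The map to these free derivatives is thus injective, hence onto. ∎

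**Lemma 10.** *Let $\mathsf D=\sum A_j\partial_j$ have constant coefficients, with $\sum k_jA_j$ injective for every $k\in\mathbb C^3\setminus\{0\}$. Let $t$ be smooth on a connected open set, with $|\mathsf Dt|\le C|t|$ locally. If $t$ vanishes on a nonempty open subset, then $t=0$.*

*Proof.* For linear $\psi$, Plancherel's theorem gives $\tau|\nabla\psi|\,\|e^{\tau\psi}v\|\lesssim\|e^{\tau\psi}\mathsf Dv\|$. A partition of unity at scale $\tau^{-1/2}$ extends this, for large $\tau$, to smooth $\psi$ without critical points on a fixed compact set, since the errors are $O(\tau^{1/2})$. Apply the estimate to a cutoff of $t$, with $\psi=-|x-x^1|$ and $t=0$ near $x^1$. Letting $\tau\to\infty$ shows that $t$ vanishes on every ball about $x^1$ in the domain. Connectedness finishes the proof. ∎

## 6. Proof of Theorem 1

### 6.1 Agreement on $U$

We may assume that $U$ is a ball. For $\phi\in C_c^\infty(U)^7$ we have $\phi=\mathcal G\mathcal L\phi=\tilde{\mathcal G}\mathcal L\phi$ in $U$. Applying $\tilde{\mathcal L}$ gives $\tilde{\mathcal L}=\mathcal L$ on $U$.

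From the operator one reads off

$$\nu,\ a,\ b,\ c,\ G,\ \lambda_*,\ \beta,\ b\varrho,\ \alpha+c\varrho,\ \rho_*+c\varrho^2 .$$

In class (P), the imaginary part of the last quantity determines $\varrho>0$. In class (C), $b\varrho$ determines $\varrho$. In class (D), $\varrho=0$. So the media agree on $U$.

Let $W$ be the component containing $U$ of the interior of the set where the media agree. Suppose $W\ne\Omega$. Then there is a ball $B\subset W$, with $\overline B\subset\Omega$, whose boundary contains a point $x^0\notin W$. We shall show that the media agree near $x^0$, which is a contradiction.

### 6.2 A differential operator between the solution spaces

The Schwartz kernel of $\mathcal G$ satisfies $\mathcal L_x\mathcal G=\mathcal L_y\mathcal G=\delta(x-y)I$. So $Q_xQ_y\mathcal G$ solves a Laplace-type system in $\mathbb R^6$ off the diagonal. It is a distribution of locally finite order, so rescaled interior estimates show that it is temperate.

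On $W\times W$, the difference $\tilde{\mathcal G}-\mathcal G$ solves the homogeneous equation in both variables. It vanishes on $U\times U$, and hence on $W\times W$. We may therefore define

$$K(x,y)=\begin{cases}\tilde{\mathcal G}(x,y),&y\in W,\\ \mathcal G(x,y),&x\in W.\end{cases}$$

Off the diagonal, $\tilde{\mathcal L}_xK=\mathcal L_yK=0$.

Apply Theorem 4 to $\tilde Q_xQ_yK$, and take the $(E,u,p)$ components in each factor. This extends $K$ to a temperate function on $O\times O$, for a ball $O\ni x^0$.

The two equations persist. Indeed, apply $\tilde{\mathcal L}_x$ to the $(E,u,p)$ components of $\hat K$ in the first factor. The result solves a Laplace-type system in $y\in O\setminus\{x\}$ and vanishes for $y\in B$, so it is zero. The other equation follows in the same way.

For a solution of $\mathcal L\mathbf u=0$ near $x\in O$, put

$$T\mathbf u(x)=\int K(x,y)\,\mathcal L(\chi\mathbf u)(y)\,dy ,$$

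where $\chi$ is a cutoff with small support that equals 1 near $x$. This does not depend on $\chi$, because $\mathcal L_yK=0$. Moreover,

$$\tilde{\mathcal L}T\mathbf u=0,\qquad T\mathbf u=\mathbf u\ \text{ on }O\cap B. \tag{13}$$

Shrink $O$ so that $|K|\le C|x-y|^{-N}$. If $\mathbf u(y)=O(|y-x|^N)$, a cutoff at scale $\delta$ gives $T\mathbf u(x)=O(\delta)$, so $T\mathbf u(x)=0$. Hence $T\mathbf u$ is a linear combination of a fixed finite set of free derivatives.

By Lemma 9 the coefficients of this combination are unique. They are also smooth: near any point, evaluate $T$ on solutions whose free derivatives form an invertible matrix. From now on we use Lemma 9 to compare coefficients of free derivatives.

### 6.3 The operator $T$ preserves both systems of weights

Write $\tilde Y$ for the fields of $T\mathbf u$, and fix $\iota$. Suppose that each $\tilde Y$ has weight at most $\operatorname{wt}Y+m$, where $m\ge1$. Let $t(x)$ collect the parts of weight exactly $\operatorname{wt}Y+m$ of all components of all the $\tilde Y$. It takes values in a finite sum of graded pieces of the modules of Section 5. By (13), $t=0$ on $O\cap B$.

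We compute the parts of weight $\operatorname{wt}Y+m+1$ of the $\Delta\tilde Y$ in two ways. By (12) for the first medium, $\Delta$ raises the weight of a free derivative by at most one. So Leibniz's rule gives $2\sum_j\xi_j\partial_jt+O(|t|)$. By (12) for the second medium, the same quantity is $O(|t|)$. Therefore

$$\Big|\sum_j\xi_j\,\partial_jt\Big|\le C|t| .$$

The symbol of this operator is multiplication by $k\cdot\xi$, which is injective. Lemma 10 gives $t=0$.

By descending induction on $m$, each $\tilde Y$ has weight at most $\operatorname{wt}Y$, for both values of $\iota$. This means:

- from $\iota=0$: $\tilde p=gp$ for a smooth function $g$, and $\tilde E,\tilde H$ are linear in $E,H,\nabla p,p,u,\vartheta$;
- from $\iota=1$: $\tilde u,\tilde\vartheta$ are linear in $u,\vartheta,p$.

### 6.4 Rigidity

Below, constants of integration are fixed by (13) and by the agreement of the media on $O\cap B$.

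**Displacement.** Write $\tilde u=Au+\mathbf v_1\vartheta+\mathbf v_2p$. Since $\operatorname{div}\tilde u=\tilde\vartheta$, this divergence contains neither $\nabla\vartheta$, nor $\nabla p$, nor the trace-free part of $\nabla u$. So $\mathbf v_1=\mathbf v_2=0$ and $A$ is scalar. Thus $\tilde u=\phi u$ for a smooth function $\phi$.

**Electromagnetic coefficients.** Write

$$\tilde E=A_1E+A_2H+A_3\nabla p+A_4u+\mathbf v_3\vartheta+\mathbf v_4p .$$

For $\iota=0$, the expression $\operatorname{curl}\tilde E=\tilde\nu\tilde H$ has no part of weight one. This gives $\mathbf v_3=0$. It also shows that $A_4S$ is symmetric for every trace-free matrix $S$, and that $A_jS$ is symmetric for $j\le3$ and every symmetric trace-free $S$.

Taking $S=v\xi^T$ with $v\cdot\xi=0$ gives $A_4=0$. Taking $S=\xi\xi^T$ with $\xi\cdot\xi=0$ shows that every null vector is an eigenvector of $A_j$ for $j\le3$, so these matrices are scalar. Hence

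$$\tilde E=s_1E+s_2H+\nabla(s_3p)+\mathbf vp$$

with scalar functions $s_j$. Since $\operatorname{curl}\tilde H=\tilde D$, the field $\tilde H$ has the same form. Now

$$\tilde\nu\tilde H=\nabla s_1\times E+\nabla s_2\times H+\nabla p\times\mathbf v+s_1\nu H+s_2D+p\operatorname{curl}\mathbf v .$$

The antisymmetric parts of the coefficients of $E,H,\nabla p$ give $\nabla s_1=\nabla s_2=\mathbf v=0$. Therefore

$$\tilde E=E+\nabla(s_3p),\qquad \tilde H=(\nu/\tilde\nu)H .$$

The expression $\tilde D=\operatorname{curl}\tilde H$ now contains no $H$, so $\nu/\tilde\nu$ is constant. Thus $\tilde\nu=\nu$, $\tilde H=H$ and $\tilde D=D$. The coefficient of $E$ in the last identity gives $\tilde a=a$.

**Elastic moduli.** Insert the transformed fields into (11) for the second medium, and subtract $\phi\tilde G/G$ times (11) for the first. This removes $\Delta u$. The coefficient of $u$ shows that

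$$(\tilde\lambda_*+\tilde G)\nabla^2\phi+\nabla\phi\otimes\nabla\tilde G+\nabla\tilde\lambda_*\otimes\nabla\phi$$

is a scalar matrix. So the trace-free part of $\nabla^2\phi$ is $O(|\nabla\phi|)$.

A nonzero matrix of rank one is not scalar, so Lemma 10 applies to $t=\nabla\phi$. It gives $\phi=1$. The coefficient of the trace-free part of $\nabla u$ then gives $\nabla(\tilde G/G)=0$, so $\tilde G=G$. The coefficient of $\nabla\vartheta$ gives $\tilde\lambda_*=\lambda_*$.

**Fluid and coupling coefficients.** Put $\ell=b/a$ and $m=\kappa\varrho$, so that

$$w=\ell D-\kappa\nabla p+mu .$$

Since $a\ne0$, we may use $D$ in place of $E$ as a free variable. In the difference of the two momentum equations, the coefficients of $D$, $u$ and $\nabla p$ give

$$\tilde\varrho\tilde\ell=\varrho\ell,\qquad \tilde\rho_*+\tilde\varrho\tilde m=\rho_*+\varrho m,\qquad g(\tilde\alpha+\tilde m)=\alpha+m. \tag{14}$$

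The pressure equation is

$$-\operatorname{div}(\kappa\nabla p)+\nabla\ell\cdot D+\nabla m\cdot u+(\alpha+m)\vartheta+\beta p=0. \tag{15}$$

Write it for the second medium with $\tilde p=gp$, and subtract $g\tilde\kappa/\kappa$ times (15). The coefficient of $\nabla p$ gives $\nabla(g^2\tilde\kappa/\kappa)=0$. Together with the coefficients of $D$ and $u$, this yields

$$g^2\tilde\kappa=\kappa,\qquad g\nabla\tilde\ell=\nabla\ell,\qquad g\nabla\tilde m=\nabla m. \tag{16}$$

In particular $g$ vanishes nowhere. We show that $g=1$ in each class.

*Class (D).* Here $\kappa=\tilde\kappa=1$, so $g=1$.

*Class (P).* We have $\varrho m=\varrho^2c-a(\varrho\ell)^2$. So (14) gives $\tilde\rho_*+\tilde\varrho^2\tilde c=\rho_*+\varrho^2c$. Taking real parts gives $\tilde\rho_*=\rho_*$, and then $\tilde\varrho^2\tilde\kappa=\varrho^2\kappa$. By (16), $g=\tilde\varrho/\varrho$ and $\tilde m=m/g$. The last equation of (16) becomes $m\nabla g=0$. Since $m\ne0$, we get $g=1$.

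*Class (C).* Equations (14) and (16) give $g^2\tilde\ell\tilde m=\ell m\ne0$. Differentiating and using (16),

$$\frac{2\nabla g}g=\Big(\frac1\ell-\frac1{g\tilde\ell}\Big)\nabla\ell+\Big(\frac1m-\frac1{g\tilde m}\Big)\nabla m .$$

So $t=(g-1,\tilde\ell-\ell,\tilde m-m)$ satisfies $|\nabla t|\le C|t|$ locally, and hence vanishes.

With $g=1$, (16) gives equality of $\kappa,\ell,m$, and hence of $b,c,\varrho$. Then (14) gives equality of $\rho_*$ and $\alpha$. The coefficient of $p$ in (15) gives equality of $\beta$. The media agree on $O$, which proves Theorem 1. ∎

## 7. Proofs of Corollary 2 and Theorem 3

**Proof of Corollary 2.** We first show that a solution of $\mathcal L\mathbf u=0$ in $U$ vanishes if either $u=0$ or $E=0$.

Suppose $u=0$. Then (11) gives $\varrho w=\alpha\nabla p$, so $bE=w+c\nabla p$ is a gradient. Hence $H=D=0$ and $w=-\kappa\nabla p$. Thus $(\alpha+\varrho\kappa)\nabla p=0$, and $\nabla p=0$ because $\operatorname{Im}\kappa>0$. It follows that $w=E=0$ and $\beta p=0$.

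Suppose $E=0$. Then $H=D=0$, so $F=w=0$. Hence $p=-C\vartheta$ and $\varrho u=\nabla p$. Equation (11) becomes

$$(\lambda+2G-C\rho/\rho_f)\nabla\vartheta=0 .$$

So $\nabla p=0$, then $u=0$, and then $p=0$.

On $U\times U$, the kernel $\tilde{\mathcal G}-\mathcal G$ is smooth and solves the homogeneous system in each variable. By hypothesis, its entries with a $u$-index in $x$ and an $E$-index in $y$ vanish. The first case, applied in $x$, shows that all entries with an $E$-index in $y$ vanish. The second case, applied in $y$, shows that the whole kernel vanishes. Now apply Theorem 1. ∎

**Proof of Theorem 3.** Push a small piece of $\Gamma$ outward to obtain a smooth domain $\Omega'\supset\Omega$ with $\partial\Omega\setminus\partial\Omega'\Subset\Gamma$. Since the Taylor series agree, the two sets of coefficients have a common smooth extension to the added region. We take that region small enough that the strict inequalities persist.

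Let $\mathcal H_0$ be the energy space on $\Omega'$ with zero Dirichlet trace. For Pride's system it is $H_0(\operatorname{curl})\times(H^1_0)^3\times H_0^1$.

The operators $\mathcal L,\tilde{\mathcal L}:\mathcal H_0\to\mathcal H_0'$ are Fredholm of index zero. This is standard for the Maxwell and Lamé systems. For Pride's system,

$$-\operatorname{Im}\mathfrak a(\mathbf u,\bar{\mathbf u})=\omega^{-1}\int\sigma|E|^2+2L\operatorname{Re}(E\cdot\bar F)+k|F|^2 .$$

By Korn's inequality and $L^2<\sigma k$, the form $\operatorname{Re}\mathfrak a-t\operatorname{Im}\mathfrak a$ is coercive for large $t$, up to a multiple of the compact form $\|u\|_{L^2}^2+\|p\|_{L^2}^2$.

We next remove any kernel. Fix a closed ball $B'\subset\Omega'\setminus\overline\Omega$ and a basis $\mathbf u_i$ of $\ker\mathcal L$. By unique continuation, there are test functions $\phi_i$ supported in $B'$ with $\int\phi_i\cdot\mathbf u_j=\delta_{ij}$. Put $\mathcal K_0=\sum\phi_i\otimes\phi_i$. Pairing with the $\mathbf u_j$ shows that $\mathcal L+\mathcal K_0$ is injective, hence invertible. Construct $\mathcal K_1$ likewise for $\tilde{\mathcal L}$.

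For all but finitely many $t$, the operator $\mathcal K=(1-t)\mathcal K_0+t\mathcal K_1$ makes both $\mathcal L+\mathcal K$ and $\tilde{\mathcal L}+\mathcal K$ invertible. Their inverses $\mathcal G,\tilde{\mathcal G}$ restrict to Green operators on the connected set $\Omega'\setminus B'$.

Let $U=\Omega'\setminus(\overline\Omega\cup B')$ and let $\phi$ be a test function supported in $U$. The Cauchy data of $\mathcal G\phi|_\Omega$ belong to $\mathcal C_\Gamma$. Replace $\mathcal G\phi$ inside $\Omega$ by a solution for the second medium with the same data. The Dirichlet traces match, so the result lies in $\mathcal H_0$. The Neumann traces match on $\Gamma$, so it solves $(\tilde{\mathcal L}+\mathcal K)\mathbf u=\phi$. Hence $\tilde{\mathcal G}\phi=\mathcal G\phi$ in $U$.

Theorem 1 finishes the proof for Pride's system. For the Maxwell or Lamé system, first complete it to a medium of class (D) by adding the missing summands, with constant coefficients and fixed fundamental solutions. ∎
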